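\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pj}{\mathbb P}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\nb}{\nabla}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\sM}{\mathsf M}
\newcommand{\err}{\mathfrak e}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\sd}{sd}

\title{Estimating Volumes and Normalizing Constants with\\
Almost Linearly Many Projections: Algorithms and Lower Bounds}
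\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many convex optimization problems must one solve in order to integrate a log-concave function? We study the estimation of $Z=\int_{\R^d}e^{-f(x)}\,dx$ to relative error $\ep$ when $f$ is accessed through its proximal map. The convex function $f$ may be nonsmooth, may be infinite outside a convex set, and need not be strongly convex. If the covariance of $e^{-f}/Z$ lies between $I$ and $\kappa I$, we show that
$\frac{d\sqrt\kappa}{\ep^2}(d\kappa/\ep)^{o(1)}$
queries suffice. In particular, the volume of a near-isotropic convex body can be estimated with $(d/\ep^2)^{1+o(1)}$ Euclidean projections. We prove that $(d/\ep^2)^{1-o(1)}$ projections are necessary. For smooth, strongly convex $f$, our upper bound also holds for gradient queries, which closes the gap in $d$ left by Ge, Lee and Lu.
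\end{abstract}

\section{Introduction}

Let $f:\R^d\to(-\infty,\infty]$ be closed and convex, with
\[
0<Z:=\int_{\R^d}e^{-f(x)}\,dx<\infty,\qquad \pi:=e^{-f}/Z .
\]
Volumes of convex bodies, and marginal likelihoods of log-concave Bayesian models, are integrals of this form. Since \cite{DFK} it has been known that they can be approximated in polynomial time, and the question has been at what cost.

Ge, Lee and Lu \cite{GLL} studied the most regular case, in which $f$ is smooth and strongly convex with condition number $\kappa$. They gave an algorithm with $\widetilde\cO((d^{4/3}\kappa+d^{7/6}\kappa^{7/6})/\ep^2)$ gradient queries and a lower bound of $d^{1-o(1)}/\ep^{2-o(1)}$. They asked which exponent of $d$ is correct. They also asked whether multilevel methods can help for volumes of convex sets, and for densities restricted to convex sets.

In optimization, constraints and nonsmoothness cost nothing once the proximal map
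\[
\prox_{tf}(z)=\operatorname*{argmin}_w\Bigl\{f(w)+\frac{|w-z|^2}{2t}\Bigr\}
\]
is available. We show that the same is true for integration. A \emph{proximal query} $(z,t)$ returns $\prox_{tf}(z)$ and the value of $f$ there. If $f$ is the convex indicator $\iota_K$ of a body $K$, this is the Euclidean projection onto $K$. Our only assumption concerns the position of $\pi$:
\begin{equation}\label{e:pos}
I\preceq\Cov(\pi)\preceq\kappa I,\qquad |\E_\pi X|\le 2d\sqrt\kappa .
\end{equation}
For a convex body containing the origin, the second condition follows from the first \cite{KLS}.

\begin{theorem}[Upper bound]\label{t:ub}
For every $\gamma>0$ there is a constant $C_\gamma$ such that, under \eqref{e:pos}, the algorithm of Section~\ref{s:tech} estimates $Z$ within a factor $1\pm\ep$, with probability at least $3/4$, using at most
\[
C_\gamma\,\frac{d\sqrt\kappa}{\ep^2}\Bigl(\frac{d\kappa}{\ep}\Bigr)^{\gamma}
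\]
proximal queries.
\end{theorem}

The number of vector operations in $\R^d$ obeys the same bound.

\begin{cor}\label{c:main}
The bound of Theorem~\ref{t:ub} also holds for:
\begin{enumerate}
\item the number of projections needed to estimate the volume of a convex body satisfying \eqref{e:pos};
\item the number of first-order queries to $f_0$ and projections onto $K$ needed to estimate $\int_Ke^{-f_0}$, where $f_0$ is convex and $1$-smooth, $K$ is closed and convex, and $f=f_0+\iota_K$ satisfies \eqref{e:pos};
\item the number of first-order queries needed when $f$ is smooth and strongly convex with condition number $\kappa$ and is minimized at the origin.
\end{enumerate}
\end{cor}

The proof needs a sampler that combines square-root dependence on the condition number with subpolynomial dependence on the dimension. We construct one for Gaussian-smoothed potentials.

\begin{theorem}[Accelerated sampling]\label{t:samp}
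Fix $\gamma,B>0$. Let $V:\R^d\to\R$ be $\alpha$-strongly convex and $1$-smooth, let $U(x)=\E V(x+G)$ with $G$ standard Gaussian, and let $\mu\propto e^{-U}$. For $n\ge d+1/\alpha$ there is a Markov kernel $\cK$, computable with $\cO(\alpha^{-1/2}n^\gamma)$ queries to $\nb V$, such that every measure $0\le\nu\le\mu$ satisfies
\[
\|\nu\cK-\nu(\R^d)\mu\|_{\TV}\le n^{-B}.
\]
\end{theorem}

The dependence on $d$ and $\ep$ in Theorem~\ref{t:ub} is optimal.

\begin{theorem}[Lower bound]\label{t:lb}
For every $\gamma>0$, all large $d$ and all $\ep\le1/2$, any algorithm that estimates the volume of convex bodies satisfying \eqref{e:pos} with $\kappa=2$ within $1\pm\ep$, with probability $3/4$, must make $\Omega_\gamma((d/\ep^2)^{1-\gamma})$ projections.
\end{theorem}

\subsection{Notation and Assumptions}

We assume $d\ge2$ and $\ep\le1/2$, and work with exact real arithmetic. The letters $G,G',N$ denote standard Gaussian vectors. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|_p$ for its $L^p$ norm, and $\sd$ for standard deviation.

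Fix a small $\gamma>0$. Let $n\ge d\kappa/\ep$, enlarged if necessary to exceed a threshold depending on $\gamma$, and put
\[
\la=n^{-\gamma}.
\]
Constants $C$ may depend on $\gamma$ and on other fixed orders of approximation, but never on $n$, $d$ or $f$. So $C\log^Cn\le1/\la$. The symbol $\cO^*(\cdot)$ hides a factor $\la^{-\cO(1)}$ with an absolute exponent. It suffices to prove our bounds in this form and then rename $\gamma$.

Let $c=\E_\pi X$ and $R^2=C\kappa\log n$. For a suitable $C$, the Poincar\'e constant of $\pi$ is at most $R^2$, by (T1) in Appendix~\ref{s:tools}, where the cited facts (T1)--(T7) are collected.

\subsection{Roadmap}
Section~\ref{s:rel} discusses earlier work. Section~\ref{s:ann} gives a multilevel annealing scheme for $e^{-f}$ times a Gaussian factor. Section~\ref{s:main} explains the sampler, shows how to remove the Gaussian factor, and states the algorithm. Section~\ref{s:lb} describes the lower bound. All proofs are in the appendices.

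\section{Related works}\label{s:rel}

The closest work is \cite{GLL}, which improved on \cite{BDM} by combining annealing with multilevel Monte Carlo \cite{Giles} over step sizes. Our levels instead control how sharply the nonsmooth features of $f$ are resolved. For well-rounded convex bodies, Gaussian cooling uses $\widetilde\cO(d^3/\ep^2)$ membership queries \cite{CV}. See \cite{LPST} for the cost of reaching such a position.

Projections and Moreau envelopes have long been used for sampling \cite{Per,BDMP,BEL}, and \cite{BDMP} applies them to volume computation. These methods fix one smoothing parameter or step size, small enough to make the bias negligible. The proximal sampler \cite{LST,CCSW} assumes an oracle that \emph{samples} from $e^{-f}$ times a Gaussian. Our oracle only minimizes.

For smooth targets, $\widetilde\cO(\sqrt\kappa\,d^{1/4})$ queries suffice from a warm start \cite{BPS,YGC}. Following smoothed Picard HMC \cite{Picard}, OpenAI \cite{OAI} showed that $d^{o(1)}$ queries suffice when $\kappa=2$; see \cite{Guo} for extensions and \cite{ZS} for a superpolylogarithmic lower bound. For fixed $\kappa$, the exponent in Corollary~\ref{c:main}(3) is the one that standard annealing would give with a sufficiently accurate sampler of this kind. Such a sampler does not cover constraints, because the smooth approximations of a constraint have condition number polynomial in $d$.

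Two ideas in Appendix~\ref{s:B} come from \cite{OAI}. One is a stationary flow that turns noisy gradient evaluations into a Gaussian centered at the desired mean. The other is recursion through points known only up to Gaussian noise. We give a self-contained version for plain Gaussian convolutions, and add the property that makes acceleration possible, Lemma~\ref{l:mean}(c). The spectral gap argument uses the corrector from $L^2$ hypocoercivity \cite{DMS,CLW}.

From convex geometry we use the Gaussian comparison theorem of Bizeul and Klartag \cite{BK} and Klartag's Poincar\'e inequality \cite{Kla}. The KLS conjecture is now a theorem (see \cite{BKL}), but we do not need its full strength. Lemma~\ref{l:poly} concerns Eldan's stochastic localization \cite{Eldan}, and its proof uses iterated Poincar\'e inequalities as in \cite{AW}.

\section{Annealing for Estimating a Confined Normalizing Constant}\label{s:ann}

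Call a pair $(y,h)$ \emph{admissible} if $1\le h\le n^2$ and $|y-c|^2\le hd/\la^2$. For such a pair let
\[
g(x)=f(x)+\frac{|x-y|^2}{2h},\qquad Z_g=\int e^{-g},\qquad \pi_g=e^{-g}/Z_g .
\]
We smooth $g$ twice, first by a Moreau envelope and then by a Gaussian average:
\[
V_t(x)=\min_w\Bigl\{g(w)+\frac{|w-x|^2}{2t}\Bigr\},\qquad
U_{t,r}(x)=\E V_t(x+rG),\qquad
\Phi(t,r)=\log\int e^{-U_{t,r}} .
\]
The function $V_t$ is $t^{-1}$-smooth and $(t+h)^{-1}$-strongly convex. Its gradient costs one proximal query to $f$, with parameter $th/(t+h)$. Write $\mu_{t,r}\propto e^{-U_{t,r}}$. Since $U_{t,r}(x)$ is jointly convex in $(x,t,r)$, the function $\Phi$ is concave by Pr\'ekopa's theorem.

The basic quantity is
\[
D(\si)=\la^{-4}d\min\{\si,1\}.
\]
To interpret it, think of a cube. A typical point is within distance $\si$ of about $d\si$ facets, so smoothing at scale $\si$ changes the log-volume by about $d\si$. The lower bound on the covariance makes this true in general.

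\begin{lemma}[Effect of smoothing]\label{l:sand}
If $r^2\le t$, then $\Phi(t,r)\ge\log Z_g$. Moreover, let $\pi_g^t$ be the density of $X+\frac{\sqrt t}{\la}(X-c)+\sqrt t\,G$ for $X\sim\pi_g$. If $n^{-2}\le\si\le1$ and $t\le2\si^2$, then for all $r$,
\[
e^{-U_{t,r}}\le e^{-V_t}\le e^{D(\si)}Z_g\,\pi_g^t .
\]
\end{lemma}

We anneal from very large $\si$ to very small $\si$, halving $\si$ at each level. \emph{Level $\si$} is the segment
\[
t(u)=\si^2(1-3u/4),\qquad r(u)=\si(1-u/2),\qquad 0\le u\le1,
\]
from $(\si^2,\si)$ to $(\si^2/4,\si/2)$. On it, $\si^2/4\le r^2\le t\le\si^2$. Write $\mu_u$ and $\Phi(u)$ along the segment. For $x\sim\mu_u$ put
\begin{equation}\label{e:W}
W=\tfrac12\dot t\,|\nb V_t(x+rG)|^2-r\dot r\,\nb V_t(x+rG)\cdot\nb V_t(x+rG').
\end{equation}

\begin{lemma}[Variance at one level]\label{l:var}
Let $\si\ge n^{-2}$ and $D=D(\si)$. Then $\E W=\Phi'(u)$, $|\Phi'(u)|\le CD$ and $\Var W\le CD$. For every fixed $p\ge2$,
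\[
\|W\|_p\le C(1+D),\qquad \|\partial_u\log\mu_u\|_{L^p(\mu_u)}\le C\sqrt{1+D}.
\]
\end{lemma}

So level $\si$ needs about $d\si/\ep^2$ samples. By Theorem~\ref{t:samp} each costs about $\sqrt h/\si$ queries. The product does not depend on $\si$, and there are $\cO(\log n)$ levels.

\begin{prop}\label{p:conf}
Let $(y,h)$ be admissible.
\begin{enumerate}
\item For $n^{-2}\le\si\le1$, we can sample from $\mu_{\si^2,\si}$ with total variation error $1/n$ using $\cO^*(\sqrt{dh/\si}+\sqrt h/\si)$ queries.
\item We can estimate $\log Z_g$ within $\la^{1/4}\ep$, with probability $1-\la^{1/4}$, using $\cO^*(d\sqrt h/\ep^2)$ queries.
\end{enumerate}
\end{prop}

\section{Estimating the Normalizing Constant using Acceleration and Extrapolation}\label{s:main}

\subsection{Insufficiency of Earlier Samplers}

Take $h$ and $\ep$ of order one. Level $\si$ has condition number $\si^{-2}$ and needs $d\si$ samples, and we must go down to $\si\approx1/d$. A sampler that is linear in the condition number gives a total of $d^2$. An accelerated sampler with a factor $d^{1/4}$ gives $d^{5/4}$. To reach $d^{1+o(1)}$ we need acceleration and subpolynomial dimension dependence together.

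\subsection{Accelerated Sampling}

We simulate Hamiltonian dynamics for $U$. The force $\nb U$ is a Gaussian average and can only be estimated. One can hide the estimation error inside fresh Gaussian noise added to the momentum. But that noise acts as friction in every direction, and it destroys acceleration.

We hide the error in a Gaussian component of the \emph{existing} momentum. The routine in Lemma~\ref{l:mean} receives this component as a seed and returns a new Gaussian in its place. In a direction $v$, the new Gaussian differs from the seed by an amount controlled by $v^\top\nb^2U\,v$. The friction therefore acts only where $U$ is curved, and slowly varying functions still see ballistic motion.

\subsection{Removing the Confinement}

We cannot let $h\to\infty$ in Proposition~\ref{p:conf}. Without the Gaussian factor we have no adequate bound on the covariance of the \emph{smoothed} measures. Instead we extrapolate from a constant number of confined integrals. Define
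\[
\Lambda_t(y)=\log\E_{X\sim\pi}\exp\bigl(tX\cdot y-t^2|X|^2/2\bigr).
\]

\begin{lemma}[Polynomial approximation]\label{l:poly}
For every $k\ge1$ there are constants $M$ and $C$, depending only on $k$, and a polynomial $\mathcal P(t,y)$ of total degree less than $M$, such that $\mathcal P(0,\cdot)=0$ and, for $X\sim\pi$ and $0<Rt\le1/C$,
\[
\E\bigl|\Lambda_t(tX+G)-\mathcal P(t,tX+G)\bigr|\le Cd\,(Rt)^{k+1}.
\]
\end{lemma}

The polynomial depends on $\pi$ and is never computed. For a point $x_0$ and a Gaussian vector $G$, consider
\begin{equation}\label{e:I}
I(t)=\log\int e^{-f(x)-|t(x-x_0)-G|^2/2}\,dx=\log Z+\Lambda_t(tx_0+G)-\tfrac12|tx_0+G|^2 .
\end{equation}
If $x_0$ is a typical point of $\pi$, then $I$ is very close to a polynomial in $t$. Its value at $0$ is then determined by $M$ values at positive $t$, and each of those is a confined integral.

\subsection{Technical Issues}\label{s:tech}

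We still need the typical point. It turns out to be enough to come within a short distance of an exact sample.

\begin{lemma}[Cold start]\label{l:cold}
With $\cO^*(d\sqrt\kappa)$ queries we can produce a point $x_0$ that can be coupled with $X\sim\pi$ so that $\Pj(|x_0-X|>R/\la^2)\le C\la$.
\end{lemma}

The proof takes a few long steps of the proximal sampler. While the current point is far from equilibrium, a step needs only crude accuracy, and the saving pays for its length.

\paragraph{Algorithm.} Choose a constant $k$ with $d\la^{3k}\le n^{-3}$. Let $M$ be as in Lemma~\ref{l:poly}, and let $\tau=\la^3/R$.
\begin{enumerate}
\item Compute $x_0$ by Lemma~\ref{l:cold}, and draw $G$.
\item For $i=1,\dots,M$, estimate $I(i\tau)$ by Proposition~\ref{p:conf}(2), with $y=x_0+G/(i\tau)$ and $h=(i\tau)^{-2}$. Call the estimate $\widehat I_i$.
\item Return $\widehat Z=\exp\bigl(\frac12|G|^2+\sum_{i=1}^M(-1)^{i-1}\binom Mi\widehat I_i\bigr)$.
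\end{enumerate}

\section{Lower Bound on the Number of Queries}\label{s:lb}

We adapt the independent cells of \cite{GLL} to convex bodies. The hard body is a product of balls of constant dimension, each with many small caps that are independently kept or removed. A projection reveals the status of one cap in each factor. Until a constant fraction of the caps has been examined, the unexamined ones make the log-volume fluctuate by more than $\ep$. Appendix~\ref{s:D} has the details.

\section{Conclusion and Future Work}

For log-concave functions in near-isotropic position, integration costs $(d/\ep^2)^{1\pm o(1)}$ convex optimizations, regardless of smoothness or constraints. Three questions remain. We assume the position \eqref{e:pos}, and do not know whether it can be found with $d^{1+o(1)}$ optimization queries. We do not prove that the factor $\sqrt\kappa$ is necessary for proximal queries. Finally, $C_\gamma$ grows very quickly as $\gamma\to0$, and it would be useful to replace the subpolynomial factor by logarithms.

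\appendix

\section{Proofs for the Annealing Strategy}\label{s:A}

\begin{lemma}\label{l:core}
There is a symmetric convex set $T$ with $\Pj(G\in T)\ge1-n^{-3}$ such that every $u\in T$ satisfies $|u|^2\le d/\la$ and $f(c+\la u)\le\inf f+2d$.
\end{lemma}

\begin{proof}
By (T3) and Jensen's inequality, $f(c)\le\E_\pi f\le\inf f+d$. So $K=\{u:f(c+u)\le\inf f+2d\}$ is a convex body with $0$ in its interior. Convexity along the segment from $c$ to $c+u$ shows that its gauge satisfies
\[
\|u\|_K\le1+\frac{f(c+u)-\inf f}d .
\]
Hence $\E_\pi\|X-c\|_K\le2$. Let $\Sigma=\Cov\pi\succeq I$. Jensen's inequality and (T2) give $\E\|G\|_K\le\E\|\Sigma^{1/2}G\|_K\le C\log n$.

The norm $\|u\|_K+\|-u\|_K+|u|/\sqrt d$ therefore has Gaussian mean at most $C\log n$. By Gaussian concentration, its ball $T$ of radius $\la^{-1/2}\ge C\log^2n$ has probability at least $1-n^{-3}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sand}]
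Apply (T6) to $\phi(u)=g(x+ru)$. This gives $e^{-U_{r^2,r}(x)}\ge\E e^{-g(x+rG)}$. Integrating in $x$ yields $\Phi(r^2,r)\ge\log Z_g$, and $\Phi$ is increasing in $t$. This proves the first claim.

We have $U_{t,r}\ge V_t$ by Jensen's inequality. For the last inequality let $s=\sqrt t/(\la+\sqrt t)$, so that $(1-s)\sqrt t=s\la$ and
\[
Z_g\pi_g^t(z)=(1-s)^d\,\E\exp\bigl[-g\bigl((1-s)(z+\sqrt tG)+sc\bigr)\bigr].
\]
Let $w=z+\sqrt t\,v$ attain the minimum in $V_t(z)$, so $V_t(z)=g(w)+|v|^2/2$. If $G=v+u$ with $u\in T$, the argument of $g$ above equals $(1-s)w+s(c+\la u)$. Lemma~\ref{l:core} and admissibility give $g(c+\la u)\le\inf g+4d/\la^2$. By convexity, the value of $g$ above is then at most $g(w)+4sd/\la^2$.

Since $T$ is symmetric, $\Pj(G\in v+T)\ge e^{-|v|^2/2}\Pj(G\in T)$. Also $s\le-\log(1-s)\le\sqrt t/\la$. Together these give
\[
Z_g\pi_g^t(z)\ge\exp\bigl(-V_t(z)-5d\sqrt t/\la^3-2n^{-3}\bigr)\ge e^{-V_t(z)-D(\si)}.\qedhere
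\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:var}]
Write $V=V_t$, $U=U_{t,r}$ and $\mu=\mu_u$. Let $S(x)=\E_G|\nb V(x+rG)|^2$, so that $S\ge|\nb U|^2$.

\emph{Size of $S$.} We claim that $\Phi(2t,r)-\Phi(t,r)\le D$. For $\si\le1$ this is Lemma~\ref{l:sand}. For $\si>1$, move the minimizer of $g$ to $0$. Then $V_{2t}(2x)\ge V_t(x)$ and $V_t\le U\le V_t+d/2$, so the difference is at most $d\log2+d/2\le D$.

The function $V_{2t}$ is the Moreau envelope of $V_t$ with parameter $t$. A gradient step of length $t/2$ shows that $V_{2t}\le V-\frac t4|\nb V|^2$. Hence $U_{2t,r}\le U-tS/4$, and
\begin{equation}\label{e:S}
\E_\mu e^{tS/4}\le e^D,\qquad \E_\mu[tS]\le4D,\qquad \|tS\|_p\le C(1+D).
\end{equation}

\emph{Fluctuations of $S$ and $|\nb U|^2$.} We have $\nb S=2\E_G[\nb^2V\,\nb V]$ and $0\preceq\nb^2V\preceq I/t$. By Cauchy--Schwarz, $(v\cdot\nb S)^2\le4(v^\top\nb^2Uv)S/t$ for all $v$. So for $\phi=tS$,
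\[
\nb\phi^\top(\nb^2U)^{-1}\nb\phi\le4tS .
\]
The same bound holds for $\phi=t|\nb U|^2$. By (T4) and \eqref{e:S}, both functions have variance at most $CD$ and centered $L^p$ norm at most $C\sqrt{1+D}$.

\emph{Fluctuations of $\Delta U$.} Let $\cL U=\Delta U-|\nb U|^2$, which has mean zero. For $|a|\le1/4$, the map $x\mapsto x+at\nb U(x)$ is a diffeomorphism. Changing variables, and using $\log(1+z)\ge z-z^2$ for $|z|\le1/2$,
\[
1=\E_\mu\bigl[\det(I+at\nb^2U)\,e^{U(x)-U(x+at\nb U)}\bigr]\ge\E_\mu\exp\bigl((a-a^2)t\cL U-2a^2tS\bigr).
\]
Cauchy--Schwarz and \eqref{e:S} give $\E_\mu\exp(\frac12(a-a^2)t\cL U)\le e^{4a^2D}$. Taking $a=\pm1/(4\sqrt{1+D})$ shows that $\|t\cL U\|_p\le C\sqrt{1+D}$.

\emph{Conclusion.} Since $\partial_tV=-\frac12|\nb V|^2$ and $\partial_rU=r\Delta U$,
\[
\partial_uU=-\tfrac12\dot tS+r\dot r\,(|\nb U|^2+\cL U),\qquad |\dot t|+|r\dot r|\le Ct .
\]
The bound on $\partial_u\log\mu_u=-\partial_uU+\E_\mu\partial_uU$ follows. Next, $\E[W\mid x]=\frac12\dot tS-r\dot r|\nb U|^2$. This has mean $-\E_\mu\partial_uU=\Phi'(u)$, of size at most $CD$, and it has variance at most $CD$.

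The map $G\mapsto\nb V(x+rG)$ is $(r/t)$-Lipschitz. So the Gaussian Poincar\'e inequality gives $\Var(W\mid x)\le CtS$, and Gaussian concentration gives $\E[|W|^p\mid x]\le C(1+tS)^p$. Now use \eqref{e:S}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:conf}]
Let $\si_*$ be the final scale. It is the given $\si$ in part (1), and $\la^5\ep/d$ in part (2). Start at $\si_0=2^j\si_*\in[n^{10},2n^{10}]$.

One query gives the minimizer $x^*$ of $g$ and its value $g^*$. We have
\[
g^*+\frac{|x-x^*|^2}{2(t+h)}\le V_t(x)\le g^*+\frac{|x-x^*|^2}{2t}.
\]
So at $(t,r)=(\si_0^2,\si_0)$, the measure $\mu_{t,r}$ is within $dh/t\le n^{-17}$ of $N(x^*,tI)$ in total variation. Also $\Phi$ is within $n^{-17}$ of $-g^*-\frac d2+\frac d2\log(2\pi t)$. We may thus assume that the first sample is exact.

Divide level $\si$ into $N_\si$ equal steps, where $N_\si=\lceil\sqrt{1+D(\si)}/\la\rceil$ in part (1) and $N_\si=\lceil(1+D(\si)/\ep^2)/\la\rceil$ in part (2). This gives measures $\mu_0,\mu_1,\dots$, fewer than $n^3$ in all. Obtain $x_i$ from $x_{i-1}$ by the kernel $\cK_i$ of Theorem~\ref{t:samp} for $\mu_i$, after rescaling space by $r$. Here $\alpha=r^2/(t+h)\ge n^{-7}$, so we apply the theorem with $n^8$ in place of $n$. A step costs $\cO^*(1+\sqrt h/\si)$ queries. Summing over the levels gives both query bounds.

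\emph{Accuracy of the samples.} The $L^p(dx)$ norm of $\partial_u(\mu_u^{1/p})$ equals $p^{-1}\|\partial_u\log\mu_u\|_{L^p(\mu_u)}$. By Lemma~\ref{l:var},
\[
\|\mu_{i-1}^{1/p}-\mu_i^{1/p}\|_{L^p(dx)}\le C\la,\qquad\text{so}\qquad\mu_{i-1}\{\mu_{i-1}>2^p\mu_i\}\le(C\la)^p .
\]
Take $p$, and then $B$, to be large constants. Every measure $\nu\le\mu_{i-1}$ then satisfies $\|\nu\cK_i-\nu(\R^d)\mu_i\|_{\TV}\le n^{-30}$. By induction, $x_j$ has law within $n^{-26}$ of $\mu_j$. This proves (1).

The same induction applies to the law of the chain restricted to an event $E$ that is determined before step $j$. It gives
\begin{equation}\label{e:mix}
|\Pj(E,\ x_j\in A)-\Pj(E)\mu_j(A)|\le n^{-25}\quad\text{for every set }A.
\end{equation}

\emph{The estimate.} At each $x_i$ compute $W_i$ from \eqref{e:W}, clipped to $[-n^2,n^2]$. By Lemma~\ref{l:var} with $p$ large, clipping changes the mean by at most $n^{-10}$, and it does not increase the variance. By \eqref{e:mix}, $|\Cov(W_i,W_j)|\le n^{-10}$ for $i\ne j$.

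Estimate $\Phi(1)-\Phi(0)$ on each level by the average of its $W_i$. Since $\Phi'$ is monotone, the Riemann sum has error at most $CD/N_\si\le C\la\ep^2$. The variance is also at most $C\la\ep^2$. Finally, by Lemma~\ref{l:sand},
\[
0\le\Phi(\si_*^2,\si_*)-\log Z_g\le D(\si_*)=\la\ep .
\]
The total error has $L^2$ norm at most $C\sqrt\la\,\ep\log n$, and Chebyshev's inequality proves (2).
\end{proof}

\section{Accelerated Sampling}\label{s:B}

In this appendix $V$, $U$, $\mu$ and $n$ are as in Theorem~\ref{t:samp}, and $\la=n^{-\gamma}$. Put
\[
F=\nb V,\qquad F_r(z)=\E F(z+rG),
\]
so that $\nb U=F_1$. Since $F$ is $1$-Lipschitz, (T7) gives, for every constant vector $w$,
\begin{equation}\label{e:herm}
|\nb^i(\nb F_r\,w)|\le\sqrt{i!}\,r^{-i}|w| .
\end{equation}
Let $J$ be a large constant. Let $L_1,\dots,L_J$ be the Lagrange basis for the nodes $t_l=l/J$, and let $w_l=\int_0^1L_l$. Then $\sum_lw_l=1$, and $\bar w:=(\sum_lw_l^2)^{1/2}$ is a positive constant.

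\subsection{Stationary flows are smooth in time}

For a density $e^{-H}$ and a vector field $w$, write $\delta w=\nb H\cdot w-\operatorname{div}w$.

\begin{lemma}\label{l:flow}
Let $e^{-H}$ be a smooth, strongly log-concave density on $\R^{2d}$. Let $\Omega$ be a smooth antisymmetric matrix field, and let $0<\theta\le1$. Suppose that for all $i\ge0$ and all constant vectors $w$,
\[
|\nb^i(\nb^2H\,w)|\le C_i|w|,\qquad |\nb^i(\Omega w)|\le C_i\,a\,\theta^{-i}|w| .
\]
Then the flow $\dot\xi=b(\xi)$, where $b_i=\delta(\Omega_{i\cdot})$, preserves $e^{-H}$. In stationarity, for $0\le t\le1$,
\begin{equation}\label{e:coll}
\Bigl\|\dot\xi_{\tau t}-\sum_lL_l(t)\dot\xi_{\tau t_l}\Bigr\|_2\le C\sqrt d\,\tau^J(a/\theta^2)^{J+1}.
\end{equation}
\end{lemma}

\begin{proof}
The field $b$ grows at most linearly. All functions below grow at most polynomially, which justifies integration by parts. By antisymmetry, $\operatorname{div}(e^{-H}b)=0$, and the generator of the flow is $\mathcal Au=b\cdot\nb u=\delta(\Omega^\top\nb u)$.

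For tensor-valued $u$, put $\|u\|_{(j)}=\sum_{i\le j}\theta^i\|\nb^iu\|_2$. Use the identities
\[
\E(\delta w)^2=\E\operatorname{tr}[(\nb w)^2]+\E\,w^\top\nb^2H\,w,\qquad
\partial_i\delta w=\delta\partial_iw+(\nb^2H\,w)_i .
\]
With the Leibniz rule and the hypotheses, they give
\[
\|\delta w\|_{(j)}\le C\theta^{-1}\|w\|_{(j+1)},\qquad \|\Omega^\top\nb u\|_{(j)}\le Ca\|\nb u\|_{(j)} .
\]
Each term in the Leibniz expansion contracts just one index of a derivative of $\nb^2H$ or $\Omega$, which is the case the hypotheses cover.

Hence $\|\mathcal Au\|_{(j)}\le Ca\theta^{-1}\|\nb u\|_{(j+1)}\le Ca\theta^{-2}\|u\|_{(j+2)}$. The identity map has $\|\nb u\|_{(j)}=\sqrt{2d}$. So the $(J+1)$st time derivative of $\xi_t$ has $L^2$ norm at most $C\sqrt d(a/\theta^2)^{J+1}$ at every time. The integral form of the interpolation remainder gives \eqref{e:coll}.
\end{proof}

\subsection{Gaussian means}

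Let $\cF$ be the $\sigma$-field of the variables drawn so far. A \emph{source} for an $\cF$-measurable point $a$, with \emph{noise} $\zeta$ and \emph{error} $\err$, is a procedure with two properties. Its runs are conditionally i.i.d.\ given $\cF$. Each run can be coupled with a standard Gaussian $N$, independent of $\cF$, so that $\|\text{output}-a-\zeta N\|_2\le\err$.

The algorithm need not know $a$. We can take linear combinations of independent runs. We can raise the noise by adding a Gaussian, and lower it by a constant factor by averaging.

\begin{lemma}\label{l:mean}
For each $k\in\{0,\frac14,\frac12,\dots\}$ there are constants $C_k,\eta_k>0$ and a routine $\sM_k$ with the following properties. Its parameters are a radius $r$, a noise $s$ and a ratio $\eta$, with $r/s\le\eta\le\eta_k$. Its inputs are independent copies $z+\frac r4N_i$ of an unknown point $z$, and an independent standard Gaussian seed $P$. It uses at most $C_k\log^{C_k}(1/\eta)$ copies and queries to $F$. Its output $Y$ satisfies:
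\begin{enumerate}
\item[(a)] There is a standard Gaussian $P'$ with $\|Y-F_r(z)-sP'\|_2\le C_kr\eta^k\sqrt d$.
\item[(b)] Moving the copies by vectors $\Delta_i$ moves $Y$ by at most $\sum_i\ell_i|\Delta_i|$, for fixed numbers $\ell_i$ with $\sum_i\ell_i\le C_k$.
\item[(c)] For every vector $v$,
\[
\|v\cdot(Y-F_r(z)-sP)\|_2\le C_k\sd\bigl(v\cdot F(z+rG)\bigr)+C_kr\eta^k\sqrt d\,|v| .
\]
\end{enumerate}
\end{lemma}

By (a) and (b), $\sM_k$ with a fresh seed turns a source for $z$ with noise $r/4$ and error $\err$ into a source for $F_r(z)$. The new source has noise $s$ and error $C_k(\err+r\eta^k\sqrt d)$. This lets us solve fixed-point equations.

\begin{lemma}\label{l:pic}
Assume Lemma~\ref{l:mean} for a given $k$. Let $a_i,o_i$ be finitely many $\cF$-measurable points, and let $\rho_i\in[\rho_-,\rho_+]$. Suppose that
\[
\Bigl\|a_i-o_i-\sum_j\beta_{ij}F_{\rho_j}(a_j)\Bigr\|_2\le\err,\qquad
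\sum_j|\beta_{ij}|\le\beta\le\frac1{2C_k},\qquad \|a_i-o_i\|_2\le\err_0,
\]
and that each $o_i$ has a source with noise $\rho_i/8$ and error $\err$. Let $s'$ satisfy $\beta s'\le\rho_-/8$ and $\eta':=\rho_+/s'\le\eta_k$. Then $m$ nested layers of calls to $\sM_k$ give sources for the $a_i$ with noise $\rho_i/4$ and error at most
\[
4\err+2C_k\beta\rho_+\eta'^{\,k}\sqrt d+(C_k\beta)^m(\err+\err_0).
\]
\end{lemma}

\begin{proof}
Layer $0$ uses the source for $o_i$, with its noise raised to $\rho_i/4$. Layer $m+1$ outputs a run of the source for $o_i$, plus $\sum_j\beta_{ij}Y_j$. Here the $Y_j$ are independent runs of $\sM_k$ with radius $\rho_j$ and noise $s'$, fed by the layer-$m$ source for $a_j$. The total noise is at most $\rho_i/8+\beta s'\le\rho_i/4$, and we raise it to that value. The errors obey $E_0\le\err+\err_0$ and $E_{m+1}\le2\err+C_k\beta(E_m+\rho_+\eta'^{\,k}\sqrt d)$.
\end{proof}

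\begin{proof}[Proof of Lemma~\ref{l:mean}]
For $k=0$, raise the noise of one copy to $r$ and output $F(z+rN)+sP$. Take $P'=P$. Property (a) is the Gaussian Poincar\'e inequality, and (b) and (c) are immediate.

Assume the lemma for $k$. We construct $\sM_{k+1/4}$ for small $\eta$. Put
\[
\theta=\eta^{1/(4k+4)},\quad r_2=\theta r,\quad r_1=\sqrt{r^2-r_2^2},\quad s_1=\frac s{\sqrt2},\quad s_2=\frac s{\sqrt2\,\bar w}.
\]
From one copy, form the known point $Z_0=z+r_1X_0$, where $X_0$ is standard Gaussian. Split the seed into independent standard Gaussians $Q_0,P_1,\dots,P_J$ with $sP=s_1Q_0+s_2\sum_lw_lP_l$. Let $\cF$ be generated by $(X_0,Q_0)$.

\emph{Step 1: a stationary flow.} Define
\[
\phi(X)=\frac{F_{r_2}(z+r_1X)-F_r(z)}{s_1},\qquad
\Gamma(X)=\frac{r_1}{s_1}\int_0^1\nb F_{\rho(u)}(z+ur_1X)\,du,
\]
where $\rho(u)^2=r^2-u^2r_1^2$. Under the standard Gaussian, $\E\phi=0$. Mehler's formula shows that $\Gamma$ is the Jacobian of the solution of the Ornstein--Uhlenbeck Poisson equation for $\phi$. So $\delta\Gamma=\phi$, row by row, and $\Gamma$ is symmetric.

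Apply Lemma~\ref{l:flow} to the standard Gaussian on $\R^{2d}$, with $\Omega=\left(\begin{smallmatrix}0&-\Gamma\\\Gamma&0\end{smallmatrix}\right)$. By \eqref{e:herm} its hypotheses hold with $a=r/s$. The flow is
\[
\dot X=-\Gamma(X)Q,\qquad\dot Q=\phi(X),
\]
so $(X_t,Q_t)$ is standard Gaussian for every $t$. Put $Z_t=z+r_1X_t$. Since $a/\theta^2\le\theta$, integrating \eqref{e:coll} gives
\begin{equation}\label{e:cent}
\Bigl\|s_1Q_0+\sum_lw_lF_{r_2}(Z_{t_l})-F_r(z)-s_1Q_1\Bigr\|_2\le Cr\theta^{J-2}\sqrt d .
\end{equation}

\emph{Step 2: expressing $\Gamma(X)Q$ through smoothed gradients.} Let $X,Q$ be independent standard Gaussians. The Hermite expansion in $X$ gives
\[
\nb F_{\rho(u)}(z+ur_1X)Q=\sum_{j\ge0}u^j\Xi_j,
\]
where the $\Xi_j$ are orthogonal and $\sum_j\|\Xi_j\|_2^2\le d$.

Use Gauss--Legendre quadrature with $C\log(1/\eta)$ nodes on each of the first $C\log(1/\eta)$ intervals $[1-2^{-i},1-2^{-i-1}]$, $i\ge0$. The weights are positive and sum to at most $1$. Every monomial $u^j$ is bounded by $1$ on the concentric disc whose radius is three times the half-length of the interval. So the rule integrates all monomials over $[0,1]$ with error at most $\theta^J$, and our integrand with error at most $\theta^J\sqrt d$.

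Next fix a node $u$, and write $\rho=\rho(u)\ge r_2$ and $y=z+ur_1X$. By (T7), for $0\le b<\rho$,
\[
F_{\sqrt{\rho^2-b^2}}(y+bQ)=\sum_{j\ge0}b^j\Psi_j,\qquad \Psi_1=\nb F_\rho(y)Q,\qquad\sum_{j\ge1}\rho^{2j}\|\Psi_j\|_2^2\le\rho^2d,
\]
with orthogonal $\Psi_j$. Take the finite difference on the nodes $b=i\theta r_2$, $0\le i\le J$, that differentiates polynomials of degree $J$ exactly at $0$. It recovers $\Psi_1$ with error $C\theta^J\sqrt d$. Its coefficients have absolute sum at most $C/(\theta r_2)$.

Altogether, up to an $L^2$ error $C\theta^J\sqrt d$, the vector $\Gamma(X)Q$ is a linear combination of $C\log^2(1/\eta)$ terms
\[
F_{\rho(u,b)}(z+ur_1X+bQ),\qquad \rho(u,b)^2=r^2-u^2r_1^2-b^2 .
\]
The coefficients have absolute sum at most $C\eta/(\theta^2r)$. The field $\phi(X)$ is also a combination of such terms, with $(u,b)=(1,0)$ and $(0,0)$.

\emph{Step 3: sources for the flow.} For all these pairs $(u,b)$ and all $l$, consider
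\[
a_{l,u,b}=z+ur_1X_{t_l}+bQ_{t_l},\qquad o_{l,u,b}=(1-u)z+uZ_0+bQ_0,
\]
with radii $\rho(u,b)\in[r_2/2,r]$. By \eqref{e:coll} and Step 2, these points satisfy the equations of Lemma~\ref{l:pic} with
\[
\beta=C\eta/\theta^2\le C\eta^{1/2},\qquad\err=Cr\theta^J\sqrt d,\qquad\err_0=Cr\sqrt d .
\]
Since $(1-u)r\le2\rho(u,b)$, averaging a constant number of copies of $z$ gives the required source for $o_{l,u,b}$.

Choose $s'=r_2/(16\beta)$, so that $\eta'=C\eta/\theta^3\le C\eta^{1/4}$. For large constants $J$ and $m$, we obtain sources for the points $Z_{t_l}$ with noise $r_2/4$ and error at most
\[
Cr\eta^{k+1}\theta^{-3k-2}\sqrt d\le Cr\eta^{k+1/4}\sqrt d .
\]

\emph{Step 4: the output.} Feed the source for $Z_{t_l}$ to $\sM_k$, with radius $r_2$, noise $s_2$, ratio $C\theta\eta$ and seed $P_l$. Call the result $Y_l$, and output
\[
Y=s_1Q_0+\sum_lw_lY_l .
\]
The error of each of these calls is $Cr_2(\theta\eta)^k\sqrt d=Cr\eta^{k+1/4}\sqrt d$. By (b), replacing their inputs by exact copies of $Z_{t_l}$ changes $Y$ by an amount of the same order. We make this replacement for the analysis.

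Property (a) now follows from \eqref{e:cent}, with $sP'=s_1Q_1+s_2\sum_lw_lP_l'$. Indeed, $Q_1$ is standard Gaussian, and the $P_l'$ are independent standard Gaussians given $\cF$.

For (c), write
\[
Y-F_r(z)-sP=\sum_lw_l\bigl[Y_l-F_{r_2}(Z_{t_l})-s_2P_l\bigr]+\sum_lw_l\bigl[F_{r_2}(Z_{t_l})-F_r(z)\bigr].
\]
Bound the first brackets by (c) for $\sM_k$, conditionally on $\cF$. Since $Z_{t_l}+r_2G$ has law $N(z,r^2I)$, the law of total variance bounds both sums as required.

Finally, the routine has a bounded number of layers. Each consists of polylogarithmically many calls to $\sM_k$, combined linearly with bounded coefficient sums. This gives (b) and the cost.
\end{proof}

\subsection{One step of the sampler}

Consider the Hamiltonian flow $\dot x=p$, $\dot p=-F_1(x)$. It preserves $\bar\mu=\mu\otimes N(0,I)$, and Lemma~\ref{l:flow} applies to it with $a=\theta=1$. Let $A$ be a large constant. We take $k$, $J$ and $m$ so large that all errors below are at most $n^{-A}$ when $(x,p)\sim\bar\mu$.

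A \emph{step of duration $\tau\in[0,\la]$} starts from $(x,p)$. Split $p=(p_1+p_2)/\sqrt2$ by drawing a fresh $G$ and setting $p_1=(p+G)/\sqrt2$ and $p_2=(p-G)/\sqrt2$. Let $(x_u,p_{1,u})$ be the exact flow from $(x,p_1)$, and let $\cF$ be generated by $(x,p_1)$.

By \eqref{e:coll}, $x_{\tau t_l}$ equals $x+\tau t_lp_1$ plus a combination of the $F_1(x_{\tau t_j})$, up to negligible error. The coefficient sum is at most $C\tau^2$. So Lemma~\ref{l:pic}, with $s'=\la^{-1/2}$, gives sources for the points $x_{\tau t_l}$.

\emph{Momentum.} If $\tau=0$, keep $p$. Otherwise, feed the source for $x_{\tau t_l}$ to $\sM_k$, with radius $1$, noise $1/(\tau\bar w)$, ratio $C\la$ and seed $P_l$. Choose the seeds to be independent standard Gaussians with $\sum_lw_lP_l=-\bar wp_2$. Call the outputs $Y_l$, and take $(p_1-\tau\sum_lw_lY_l)/\sqrt2$ as the new momentum. By (a), (b) and \eqref{e:coll}, it is within $n^{-A}$ of
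\[
p'=(p_{1,\tau}+p_2')/\sqrt2,
\]
where $p_2'$ is a standard Gaussian independent of $\cF$. The Gaussian Poincar\'e inequality gives $\Var(v\cdot F(z+G))\le v^\top\nb^2U(z)v$. So (a) and (c) show that, for $\cF$-measurable $v$,
\begin{equation}\label{e:fric}
\|v\cdot(p_2'-p_2)\|_2\le C\tau\sum_l\bigl(\E\,v^\top\nb^2U(x_{\tau t_l})v\bigr)^{1/2}+\tau n^{-A}\|v\|_2 .
\end{equation}

\emph{Position.} This part uses separate randomness and does not use $p_2$. One more layer of calls with noise $\la^{-1/2}$ gives a source for $x^{(1)}=x_\tau$ with noise $C\la^{3/2}$. Raise that noise to $\zeta_1=\la^{5/4}$. We now remove it in stages, with $\zeta_{i+1}=\la^{1/2}\zeta_i$.

Suppose we have a source for $x^{(i)}\sim\mu$ with noise $\zeta_i$. Run it once to get $y_i\approx x^{(i)}+\zeta_iN_i$, and add this run and $N_i$ to $\cF$. Let $x^{(i+1)}\sim\mu$ be the position after following the exact flow from $(x^{(i)},N_i)$ for time $\zeta_i$.

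At time $\zeta_it_l$, the position along this flow is $(1-t_l)x^{(i)}+t_ly_i$ plus a combination of values of $F_1$, up to negligible error. The coefficient sum is at most $C\zeta_i^2$. So Lemma~\ref{l:pic} gives sources for these positions. At $t_l=1$ the leading term is the known point $y_i$. Hence one more layer gives a source for $x^{(i+1)}$ with noise $C\zeta_i^2\la^{-1/2}\le\zeta_{i+1}$.

After a constant number of stages, a single run is within $n^{-A}$ of the current point $x^{(i)}$. Call that point $x'$.

\emph{The ideal step.} The variables $p'$, $x^{(1)},N_1,N_2,\dots$ are independent, so $(x',p')\sim\bar\mu$. The implemented step ends by adding Gaussian noise of size $\zeta=n^{-A/2}$ to position and momentum. The \emph{ideal step} applies a random-walk Metropolis move for $\bar\mu$, with the same proposal, to $(x',p')$. The couplings above make the ideal step a Markov kernel that preserves $\bar\mu$.

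The Metropolis move is rejected with probability at most $C\zeta\sqrt d$. So, averaged over $(x,p)\sim\bar\mu$, the two steps differ in total variation by at most
\begin{equation}\label{e:tv}
Cn^{-A}/\zeta+C\zeta\sqrt d\le Cn^{1-A/2}.
\end{equation}
A step costs $\log^Cn$ queries.

\subsection{Proof of Theorem~\ref{t:samp}}

Let $m_*=\lceil8/(\la\sqrt\alpha)\rceil$. A \emph{round} draws a fresh momentum and does one of the following, each with probability $1/4$:
\begin{enumerate}
\item[(i)] nothing;
\item[(ii)] one step of duration $0$;
\item[(iii)] one step whose duration is uniform in $[0,\la]$;
\item[(iv)] $m$ steps of duration $\la$, where $m$ is uniform in $\{0,\dots,m_*-1\}$.
\end{enumerate}
We show that an ideal round contracts mean-zero functions in $L^2(\mu)$ by a constant factor.

Let $\varphi$ have mean $0$ and norm $1$. Let $\cE^2$ be the sum, over moves (ii)--(iv), of the mean square change of $\varphi(x)$ in stationarity. Because of the lazy move (i), it suffices to prove $\cE\ge1/C$.

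By density we may assume $\varphi=\nb U\cdot\nb\psi-\Delta\psi$ with $\psi\in C_c^\infty$. Bochner's identity and the Poincar\'e inequality give
\begin{equation}\label{e:boch}
\|\nb^2\psi\|_2^2+\E\,\nb\psi^\top\nb^2U\,\nb\psi=1,\qquad\|\nb\psi\|_2\le\alpha^{-1/2}.
\end{equation}
A step of duration $u$ moves the position by the exact flow and then by move (ii). The triangle inequality therefore gives
\begin{equation}\label{e:inter}
\frac1\la\int_0^\la\|\varphi(x_u)-\varphi(x)\|_2\,du\le2\cE .
\end{equation}

Put $\chi(x,p)=p\cdot\nb\psi(x)$. Its increment $\Delta$ over one ideal step of duration $\la$ has four parts.
\begin{enumerate}
\item The flow contributes
\[
\frac1{\sqrt2}\int_0^\la\Bigl[(p_{1,u}+p_2)^\top\nb^2\psi(x_u)\,p_{1,u}-\nb U(x_u)\cdot\nb\psi(x_u)\Bigr]du .
\]
The bracket has conditional mean $-\varphi(x_u)$ given $x_u$, and norm at most $2$ by \eqref{e:boch}. By \eqref{e:inter}, the inner product of this part with $\varphi(x)$ is at most $\la(-1+4\cE)/\sqrt2$.

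\item Replacing $p_2$ contributes $(p_2'-p_2)\cdot\nb\psi(x_\la)/\sqrt2$. This has conditional mean zero given $(x,p_1)$, so it is orthogonal to $\varphi(x)$. We have $\|\nb\psi(x_\la)-\nb\psi(x_{\la t_l})\|_2\le\la$ and $\nb^2U\preceq I$. So \eqref{e:fric} and \eqref{e:boch} bound its norm by $C\la$.

\item The stages contribute $p'\cdot(\nb\psi(x')-\nb\psi(x_\la))$. Its norm is at most $\sum_i\zeta_i\le2\la^{5/4}$.

\item The Metropolis move contributes a term of norm at most $\zeta\|\nb\chi\|_2\le\zeta(1+\alpha^{-1/2})\le\la^2$. To see this, integrate $\nb\chi$ along the proposed segment. By log-concavity, the density of $\bar\mu$ on the segment is at least the smaller of its two end values.
\end{enumerate}
Hence $\|\Delta\|_2\le C\la$ and $\E[\varphi(x)\Delta]\le\la(-\frac12+C\cE)$.

Run $m_*$ steps in stationarity. Let $\xi_m$ be the position after $m$ steps, and let $\Delta_m$ be the next increment of $\chi$. Since $\|\chi\|_2\le\alpha^{-1/2}$,
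\begin{align*}
-2\alpha^{-1/2}\le\sum_{m<m_*}\E[\varphi(\xi_0)\Delta_m]
&\le\sum_{m<m_*}\Bigl(\E[\varphi(\xi_m)\Delta_m]+C\la\|\varphi(\xi_m)-\varphi(\xi_0)\|_2\Bigr)\\
&\le m_*\la\bigl(-\tfrac12+C\cE\bigr).
\end{align*}
As $m_*\la\ge8\alpha^{-1/2}$, this forces $\cE\ge1/C$.

Let $\cK$ consist of $C\log n$ implemented rounds, which cost $\cO^*(\alpha^{-1/2})$ queries. The ideal version of $\cK$ contracts mean-zero functions by $n^{-B}/2$, and so does its adjoint. A measure $\nu\le\mu$ has density at most $1$ with respect to $\mu$, and ideal steps preserve this property. So \eqref{e:tv} and a union bound over the steps complete the proof, once $A$ is large enough. \qed

\section{Estimating the Normalizing Constant by Extrapolation}\label{s:C}

\subsection{Polynomial approximation}

\begin{proof}[Proof of Lemma~\ref{l:poly}]
Translating $X$ changes $\Lambda_t$ by a polynomial that vanishes at $t=0$, and by a shift of $y$ that is linear in $t$. After translating and scaling we may assume $\E X=0$ and $R=1$.

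Let $Y_t=tX+G$ and $m_t(y)=\E[X\mid Y_t=y]$. For a function $q$, write $\bar q(z)=\E q(z+G)$. Applying (T7) conditionally on $X$ gives
\begin{equation}\label{e:pars}
\E[q(Y_t)q'(Y_t)]=\sum_{i\ge0}\frac1{i!}\,\E\bigl\langle\nb^i\bar q(tX),\nb^i\bar q'(tX)\bigr\rangle .
\end{equation}
For symmetric tensors $T=(T_0,\dots,T_k)$, let $q_{T,t}$ be the polynomial of degree at most $k$ that satisfies $\E\nb^i\bar q_{T,t}(tX)=T_i$ for all $i\le k$. These equations form a triangular system with unit diagonal. So $q_{T,t}$ exists, is unique, and has coefficients that are polynomials in $t$.

\emph{Step 1: $m_t$ is close to a polynomial.} Let $\mathsf h(Y_t)$ have norm $1$ and be orthogonal to all polynomials of degree at most $k$ in $Y_t$. Put
\[
a_i=\E\nb^i\bar{\mathsf h}(tX),\qquad b_i=\|\nb^i\bar{\mathsf h}(tX)\|_2 .
\]
By \eqref{e:pars}, $b_i\le\sqrt{i!}$. By the Poincar\'e inequality, $\|\nb^i\bar{\mathsf h}(tX)-a_i\|_2\le tb_{i+1}$.

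Fix $1\le j\le k$. Let $q=q_{T,t}$, where $T_j=a_j$ and the other $T_i$ vanish. Then $\nb^j\bar q=a_j$. For $i<j$, the tensor $\nb^i\bar q(tX)$ has mean zero and, by the iterated Poincar\'e inequality, norm at most $t^{j-i}|a_j|$. Substituting into $\E[\mathsf h\,q]=0$ and using \eqref{e:pars},
\[
|a_j|\le j!\sum_{i<j}t^{j-i+1}b_{i+1}.
\]
Also $b_j\le|a_j|+tb_{j+1}$. So the numbers $\beta_j=t^jb_j$ satisfy
\[
\beta_j\le\beta_{j+1}+Ct^2\max_{1\le i\le k}\beta_i .
\]
For small $t$ this gives $\beta_1\le2\beta_{k+1}\le Ct^{k+1}$. For each coordinate $X_i$ we conclude that
\[
|\E[X_i\mathsf h(Y_t)]|=|\Cov(X_i,\bar{\mathsf h}(tX))|\le\beta_1\le Ct^{k+1}.
\]
By duality, each coordinate of $m_t(Y_t)$ is within $Ct^{k+1}$ of its orthogonal projection onto polynomials of degree at most $k$. That projection is also the projection of $X_i$.

\emph{Step 2: the polynomial can be taken polynomial in $t$.} Give $T$ the norm $(\sum_i|T_i|^2/i!)^{1/2}$. Define the operator $B_tT=q_{T,t}(tX+G)$, with values in $L^2$. It is polynomial in $t$. By \eqref{e:pars} and the Poincar\'e inequality,
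\[
|T|^2\le\|B_tT\|_2^2\le|T|^2+kt^2\|B_tT\|_2^2 .
\]
Hence $\|I-B_t^*B_t\|\le2kt^2$ for small $t$.

The projection of $X_i$ is $B_t(B_t^*B_t)^{-1}B_t^*X_i$. Replacing the inverse by $\sum_{j\le k}(I-B_t^*B_t)^j$ changes it by at most $Ct^{2k+2}$, and makes it polynomial in $t$. We obtain a vector polynomial $P(t,y)$, of degree bounded in terms of $k$, with
\begin{equation}\label{e:P}
\|m_t(Y_t)-P(t,Y_t)\|_2\le C\sqrt d\,t^{k+1}.
\end{equation}

\emph{Step 3: integration.} Fix $t$. Let $y_u=tuX+\mathsf B_u$ for $0\le u\le1$, where $\mathsf B$ is an independent Brownian motion. Then $y_u/\sqrt u$ has the law of $Y_{t\sqrt u}$. Put
\[
\hat m_u=m_{t\sqrt u}(y_u/\sqrt u),\qquad P_u=P(t\sqrt u,\,y_u/\sqrt u).
\]
The innovation $d\mathsf W_u=dy_u-t\hat m_u\,du$ is a Brownian motion. It\^o's formula gives $\Lambda_t(y_1)=t\int\hat m_u\cdot dy_u-\frac{t^2}2\int|\hat m_u|^2du$. Let
\[
\Theta=t\int_0^1P_u\cdot dy_u-\frac{t^2}2\int_0^1|P_u|^2du .
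\]
Then
\[
\Lambda_t(y_1)-\Theta=t\int_0^1(\hat m_u-P_u)\cdot d\mathsf W_u+\frac{t^2}2\int_0^1|\hat m_u-P_u|^2du .
\]
By \eqref{e:P}, this has $L^1$ norm at most $Cdt^{k+1}$. The same bound holds for $\Lambda_t(y_1)-\E[\Theta\mid y_1]$.

Given $y_1=y$, the path is a Brownian bridge, whatever the values of $t$ and $X$. We can write $y_u/\sqrt u=\sqrt u\,y+\sqrt{1-u}\,N$. The drift of the bridge is then $(y-y_u)/(1-u)=y-\sqrt{u/(1-u)}\,N$, which is integrable in $u$. So $\mathcal P(t,y)=\E[\Theta\mid y_1=y]$ is a polynomial of bounded degree in $(t,y)$. It vanishes at $t=0$.
\end{proof}

\subsection{The cold start}

\begin{proof}[Proof of Lemma~\ref{l:cold}]
Say that a random point $x$ is \emph{$w$-close} if it can be coupled with $X\sim\pi$ so that $\Pj(|x-X|>Rw)\le C\la$. By \eqref{e:pos} and Markov's inequality, the origin is $(d/\la)$-close.

For $\la^{-2}\le w\le d/\la$, we turn a $w$-close point into a $\la w$-close point. A constant number of such rounds proves the lemma. Changing $x$ on an event of probability $C\la$, we may assume $|x-X|\le Rw$. Set
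\[
h=R^2w/\la^2,\qquad \si=\la^6w/d,\qquad y=x+\sqrt h\,G,
\]
so that $D(\si)=\la^2w\ge1$. Since $\E|y-c|^2\le Chd$, the pair $(y,h)$ is admissible with probability $1-C\la^2$. Use Proposition~\ref{p:conf}(1) to draw $x'$ from $\mu_{\si^2,\si}$ for this pair. The cost is $\cO^*(d\sqrt\kappa)$.

Up to probability $C\la$, we may assume that this draw is exact, and that $x'$ is drawn from $\pi_g^{\si^2}$ when $(y,h)$ is not admissible. By Lemma~\ref{l:sand}, the conditional density of $x'$ given $y$ is then always at most $e^{D(\si)}\pi_g^{\si^2}$.

Compare with the experiment in which $y=X+\sqrt hG$ and the output is drawn from $\pi_g^{\si^2}$. There $\pi_g$ is the conditional law of $X$ given $y$. So the output has the law $\pi'$ of $X+\frac\si\la(X-c)+\si G'$. By convexity of relative entropy and the chain rule,
\[
\KL(x'\,\|\,\pi')\le\frac{R^2w^2}{2h}+D(\si)\le2\la^2w .
\]
The Poincar\'e constant of $\pi'$ is at most $CR^2$, so (T5) gives $W_1(x',\pi')\le CR\la^2w$. Also $W_1(\pi',\pi)\le2\si\sqrt{\kappa d}/\la\le CR\la^2w$. By Markov's inequality, $x'$ is $\la w$-close.
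\end{proof}

\subsection{Estimating the normalizing constant}

\begin{proof}[Proof of Theorem~\ref{t:ub}]
Let $t=i\tau$ with $1\le i\le M$, so that $Rt\le M\la^3$. By Lemma~\ref{l:cold}, the law of $tx_0+G$ is within $C\la+tR/\la^2\le C\la$ of the law of $tX+G$ in total variation. So Lemma~\ref{l:poly} and Markov's inequality show that, with probability $1-C\la$,
\[
|I(i\tau)-p(i\tau)|\le n^{-2}\qquad\text{for all }1\le i\le M,
\]
where
\[
p(t)=\log Z+\mathcal P(t,tx_0+G)-\tfrac12|tx_0+G|^2 .
\]
We may take $M\ge3$, so $p$ has degree less than $M$. Its $M$th finite difference vanishes, which gives
\[
\sum_{i=1}^M(-1)^{i-1}\binom Mi p(i\tau)=p(0)=\log Z-\tfrac12|G|^2 .
\]

Each $I(i\tau)$ equals $\log Z_g$ for the pair $(y,h)$ used by the algorithm. Here $R^2/(M^2\la^6)\le h\le R^2/\la^6$. By Lemma~\ref{l:cold} and Markov's inequality, these pairs are admissible with probability $1-C\la$. By Proposition~\ref{p:conf}(2), with probability $1-C\la^{1/4}\ge3/4$,
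\[
|\log\widehat Z-\log Z|\le2^M(\la^{1/4}\ep+n^{-2})\le\ep/2 .
\]
The total cost is $\cO^*(d\sqrt\kappa/\ep^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
Part (1) is the case $f=\iota_K$.

For (2), a proximal query at level $\si$ minimizes over $K$ a smooth, strongly convex function with condition number at most $1+\min\{\si^2,h\}$. Accelerated projected gradient descent \cite{Nes} solves it to accuracy $n^{-A}$, for any constant $A$, in $\cO^*(\sqrt{1+\min\{\si^2,h\}})$ iterations. Here we use that the minimizers of $f$ have norm $n^{\cO(1)}$ by \eqref{e:pos}, and that so do all query points, except with probability $1/n$.

This accuracy suffices. A step of the sampler has a bounded number of layers, with coefficient sums at most $n^{\cO(1)}$, and it ends by adding Gaussian noise of inverse polynomial size. So sufficiently small errors in the gradients have negligible effect in total variation. Their effect on $W$ and on the initial value of $\Phi$ is negligible as well.

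For $\si\le1$, the extra factor in the cost is $\cO^*(1)$. For $\si>1$, the cost per sample becomes
\[
\cO^*\bigl((1+\sqrt h/\si)\sqrt{1+\min\{\si^2,h\}}\bigr)=\cO^*(\sqrt h).
\]
So both bounds of Proposition~\ref{p:conf} are unchanged.

For (3), rescale so that $f$ is $1$-smooth. The Cram\'er--Rao and Brascamp--Lieb inequalities give $I\preceq\Cov\pi\preceq\kappa I$. Integration by parts gives $\E_\pi|X|^2\le\kappa d$. Now apply (2) with $K=\R^d$.
\end{proof}

\section{Proof of the Lower Bound}\label{s:D}

\begin{proof}[Proof of Theorem~\ref{t:lb}]
Choose $k\ge2$ with $\frac{k-1}{k+3}\ge1-\gamma$. Constants in this proof depend only on $k$. Let $B\subset\R^k$ be the centered ball with covariance $\frac32I$.

For large $N$, we can choose $N$ congruent caps of $B$ with disjoint closures and angular radius $\Theta(N^{-1/(k-1)})$. Each has relative volume
\[
v=\Theta\bigl(N^{-(k+1)/(k-1)}\bigr).
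\]
Take $m=\lfloor d/k\rfloor$ copies of $B$. In each copy, remove each cap independently with probability $1/2$. Let $K$ be the product of these bodies, with centered intervals of variance $\frac32$ in the remaining coordinates. Since $Nv\to0$, the body $K$ always satisfies \eqref{e:pos} with $\kappa=2$.

Projection onto $K$ acts factor by factor. In one factor, let $z'$ be the projection of the query onto $B$. If $z'$ lies in no removed cap, it is the answer. If it lies in a removed cap, then the projection onto $B$ minus that cap lies in the base of the cap. The base meets no other cap, so this point is the answer. A query therefore depends on the status of at most one cap per factor, and we reveal those statuses to the algorithm.

Fix the algorithm's random bits, and suppose it makes at most $N/2$ queries. Given the transcript, $L\ge mN/2$ statuses remain independent and uniform. Removing one more cap lowers $\log\operatorname{vol}K$ by at least $v$. The output is correct only if $\log\operatorname{vol}K$ lies in a certain interval of length at most $3\ep$.

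So the successful subsets of the $L$ unexamined caps contain no chain with more than $1+3\ep/v$ members. They form a union of at most that many antichains. By Sperner's theorem, the success probability is at most
\[
\frac{1+3\ep/v}{\sqrt L}.
\]
Now $v\sqrt L=\Omega(\sqrt d\,N^{-(k+3)/(2k-2)})$. If $N$ is a small enough constant multiple of $(d/\ep^2)^{(k-1)/(k+3)}$ and $d$ is large, the success probability is at most $1/2$.
\end{proof}

\section{Tools and Auxiliary Lemmas}\label{s:tools}

\begin{enumerate}
\item[(T1)] \cite{Kla} A log-concave measure on $\R^d$, $d\ge2$, with covariance at most $\kappa I$ has Poincar\'e constant at most $C\kappa\log d$.

\item[(T2)] \cite[Corollary 1.6]{BK} If $X$ is isotropic and log-concave in $\R^d$, then $\E\|G\|\le C\log d\cdot\E\|X\|$ for every gauge $\|\cdot\|$. A gauge is a finite, nonnegative, convex, positively homogeneous function.

\item[(T3)] \cite{FMW} If $\pi\propto e^{-f}$ is log-concave on $\R^d$, then $\E_\pi f\le\inf f+d$.

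\item[(T4)] \cite{BL} Marginals of log-concave functions are log-concave. If $\mu\propto e^{-U}$ with $\nb^2U\succ0$, then $\Var_\mu\phi\le\E_\mu\mathcal Q(\phi)$, where $\mathcal Q(\phi)=\nb\phi^\top(\nb^2U)^{-1}\nb\phi$. Applying this to powers of $\phi-\E\phi$ gives $\|\phi-\E\phi\|_p\le Cp\,\|\mathcal Q(\phi)^{1/2}\|_p$ for $p\ge2$.

\item[(T5)] If $\pi$ has Poincar\'e constant at most $R^2$, then $\E_\pi e^{(\phi-\E\phi)/R}\le3$ for every $1$-Lipschitz $\phi$ \cite[Section 4.4]{BGL}. The entropy inequality and Kantorovich duality then give $W_1(\nu,\pi)\le CR\,(1+\KL(\nu\|\pi))$ for every probability measure $\nu$.

\item[(T6)] Talagrand's inequality states that $W_2^2(\nu,N(0,I))\le2\KL(\nu\|N(0,I))$ \cite[Section 9.2]{BGL}. With the Gibbs variational formula it gives, for $\phi$ bounded below,
\[
-\log\E e^{-\phi(G)}\ge\E\inf_w\bigl\{\phi(w)+\tfrac12|w-G|^2\bigr\}.
\]

\item[(T7)] Let $\chi(z+\rho G)$ be square integrable, and put $\bar\chi=\E\chi(\cdot+\rho G)$. With $H_i$ the Hermite tensors,
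\[
\chi(z+\rho G)=\sum_{i\ge0}\frac{\rho^i}{i!}\langle\nb^i\bar\chi(z),H_i(G)\rangle,\qquad
\E|\chi(z+\rho G)|^2=\sum_{i\ge0}\frac{\rho^{2i}}{i!}|\nb^i\bar\chi(z)|^2 .
\]
The terms are orthogonal. Moreover, $\E_{G'}H_i(uG+\sqrt{1-u^2}\,G')=u^iH_i(G)$ for $0\le u\le1$.
\end{enumerate}

\end{document}
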